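\documentclass[11pt]{amsart}
\usepackage[textwidth=15.3cm, centering]{geometry}
\usepackage{amssymb,amsmath,microtype}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{divthm}{Divisibility theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ta}{\tilde a}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Markoff transitivity]{Transitivity modulo $p$ for Markoff-like Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Courcy-Ireland, Litman, and Mizuno proved that the non-trivial orbits on most Markoff-like surfaces over $\F_p$ have size divisible by $p$.
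We determine these orbits for every prime $p\geq5$ and all parameters covered by their theorem.
As they conjectured, there is one orbit generically, and there are exactly two or four for the special parameters.
This was known for sufficiently large $p$, and for the Markoff surface itself.
The proof uses a Galois action on the solutions, given by Jacobi sums, and needs no computer.
We deduce strong approximation for composite moduli.
\end{abstract}

\maketitle

\section{Introduction}

Gyoda and Matsushita \cite{GM} attached to a triple of parameters $a=(a_1,a_2,a_3)$ the surface
\begin{equation}\label{eqn:family}
x_1^2+x_2^2+x_3^2+a_1x_2x_3+a_2x_1x_3+a_3x_1x_2=sx_1x_2x_3,\qquad s=3+a_1+a_2+a_3,
\end{equation}
which is Markoff's when $a=(0,0,0)$.
Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$.
Exchanging the two roots of (\ref{eqn:family}) as a quadratic in $x_i$ gives the move
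\[
m_i:x_i\mapsto -x_i+sx_jx_k-a_jx_k-a_kx_j.
\]
Let $\Gamma$ be the group generated by the three moves.
For integers $a_i\geq0$, the positive integer solutions form the $\Gamma$-orbit of $(1,1,1)$ \cite[Theorem 1.1]{GM}.
Their reductions modulo a prime $p$ therefore fill out one orbit over $\F_p$, and the problem is to decide whether there are others.

For the Markoff surface, Bourgain, Gamburd, and Sarnak \cite{BGS} found an orbit missing only $O(p^{\epsilon})$ points.
Chen \cite{Chen} proved that $p$ divides the size of every non-trivial orbit, which gives transitivity for large $p$, and Martin \cite{Martin} found a short proof of this congruence.
De Courcy-Ireland, Litman, and Mizuno extended it to (\ref{eqn:family}).
Call $a\in\F_p^3$ \emph{generic} if $a_i^2\neq4$ for all $i$, and \emph{special} if it is a permutation of $(2\eps,\beta,\eps\beta)$ with $\eps=\pm1$ and $\beta\in\F_p$.

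\begin{divthm}[{\cite[Theorem 1.1]{CLM}}]
Let $p\geq5$ and $s\neq0$, and let $a$ be generic or special.
Then $p$ divides the size of each $\Gamma$-orbit of non-zero solutions of (\ref{eqn:family}) over $\F_p$.
\end{divthm}

They conjectured the number and sizes of the orbits under these hypotheses, and checked their prediction for $p<200$.
Kingsbury-Neuschotz \cite{KN} proved that the number of orbits is as predicted for all sufficiently large $p$.
His threshold is not computed, and he expects that his method would give one beyond $10^{392}$.
For the single parameter $a=(0,0,0)$, Jabara \cite{Jabara} has reached all $p\geq5$, using machine calculations for $p\leq10^{68}$.

We prove the conjecture of \cite{CLM} in full. Write $\chi$ for the quadratic character of $\F_p$.

\begin{theorem}\label{thm:generic}
Let $p\geq5$ be any prime, and let $a\in\F_p^3$ be generic with $s\neq0$.
Then the non-zero solutions of (\ref{eqn:family}) over $\F_p$ form a single $\Gamma$-orbit.
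\end{theorem}

\begin{theorem}\label{thm:special}
Let $p\geq5$ be any prime, and let $a$ be a permutation of $(2\eps,\beta,\eps\beta)$ with $s\neq0$.
If $\beta^2\neq4$, the non-zero solutions form exactly two orbits, of sizes
\[
p\,\frac{p-\chi(\beta^2-4)}{2}\quad\text{and}\quad p\,\frac{p+3\chi(\beta^2-4)}{2}.
\]
If $\beta^2=4$, they form exactly four orbits, one of size $p(p+3\chi(-1))/4$ and three of size $p(p-\chi(-1))/4$.
\end{theorem}

Theorem~\ref{thm:generic} leads to strong approximation away from an explicit set of primes.

\begin{theorem}\label{thm:composite}
Let $a_1,a_2,a_3\geq0$ be integers, and let $Q$ be a positive integer coprime to
\[
6s\cdot\gcd(a_1,a_2,a_3)\cdot(a_1^2-4)(a_2^2-4)(a_3^2-4).
\]
Then $\Gamma$ is transitive on the solutions of (\ref{eqn:family}) modulo $Q$ that are non-zero modulo each prime factor of $Q$.
Each of them is therefore the reduction of a solution in positive integers.
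\end{theorem}

\subsection{Trace coordinates}

From now on $p\geq5$.
Replacing $x$ by $sx$, we take the coefficient of $x_1x_2x_3$ to be $1$ and let $a$ be unconstrained.
In the coordinates $v_i=a_i-x_i$, the surface is
\begin{equation}\label{eqn:fricke}
F(v)=v_1v_2v_3+\sum_i(v_i^2-b_iv_i)+d=0,
\end{equation}
where $b_i=2a_i+a_ja_k$ and $d=2a_1a_2a_3+\sum_i a_i^2$.
The move $m_i$ replaces $v_i$ by $v_i-F_i$, where
\[
F_i=\partial F/\partial v_i=v_jv_k+2v_i-b_i.
\]
Let $X$ be the set of solutions over $\F_p$, and let $X^*$ be the complement of the \emph{origin} $x=0$.
A \emph{double sign change} negates $v_j,v_k$ together with $a_j,a_k$. It commutes with the moves.

Equation (\ref{eqn:fricke}) is Fricke's relation for the four-holed sphere.
Its fundamental group is free on three boundary loops $g_1,g_2,g_3$, and $X$ is the set of $\F_p$-valued characters of representations in $\SL_2(\Fbar)$ with
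\[
\tr g_i=a_i,\qquad \tr g_1g_2g_3=2,\qquad \tr g_jg_k=v_i.
\]
(To construct a representation from $v$, prescribe the Gram matrix of the traceless parts of the $g_i$, and transpose all three if necessary.)
The pure mapping class group acts through the subgroup $\Gamma^+$ of words of even length.
The Dehn twist about $g_jg_k$ acts as $\rho_i^{\pm1}$, where $\rho_i=m_km_j$.
See \cite[Section 2]{CL}.

\subsection{Method and earlier work}

The mapping class group is the geometric fundamental group of a curve over $\Q$, so a Galois group permutes the $\Gamma^+$-orbits.
Section~\ref{sec:galois} shows that suitable Galois elements rotate a conic $v_i=\alpha$ with at most two orbits, however small the order of $\rho_i$ may be.
The exceptions are described by inequalities between real cyclotomic integers.
Section~\ref{sec:conics} shows that an invariant set which is unevenly spread over one conic is unevenly spread over a whole system of conics, indexed by roots of unity.
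These cannot all be exceptional, so a Galois-stable orbit is essentially a union of conics.
The divisibility theorem then finishes the proof.

The use of conics comes from \cite{BGS}.
Summing polynomials over an orbit in characteristic $p$ is Martin's method in \cite{Martin2}.
Chen \cite{Chen2} bounds orbit sizes for the one-holed torus by degenerating to three-point covers and varying the place above $p$. Our Section~\ref{sec:galois} has these two features, but computes the Galois action instead of the stable reduction.
That computation is an analogue of Jimbo's formula \cite{Jimbo} for Painlev\'e VI, with Jacobi sums in place of beta functions as in Ihara's work \cite{Ihara}.

\section{Conic sections}\label{sec:conics}

Let $C_i(\alpha)$ be the set of points of $X$ with $v_i=\alpha$.
We call it a conic \emph{in direction $i$}.
Both $\alpha\in\F_p$ and the conic are called \emph{split}, \emph{non-split}, or \emph{parabolic} according as $\chi(\alpha^2-4)$ is $1$, $-1$, or $0$.

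\subsection{Standard forms}\label{sec:forms}

Suppose $\alpha=t+t^{-1}$ is not parabolic.
Then $t$ lies in the cyclic group $T$, where $T=\F_p^\times$ in the split case and $T=\mu_{p+1}\subset\F_{p^2}^\times$ in the non-split case.
Let $(v_j^0,v_k^0)$ be the centre of the conic, and write
\begin{equation}\label{eqn:eta}
v_j=v_j^0+\eta+\eta',\qquad v_k=v_k^0-t\eta-t^{-1}\eta'.
\end{equation}
Rational points have $\eta,\eta'\in\F_p$ in the split case and $\eta'=\eta^p$ in the non-split case.
Completing the square turns (\ref{eqn:fricke}) into
\begin{equation}\label{eqn:conic}
\eta\eta'=\frac{(\alpha-a_i)^2\,\kappa_i(\alpha)}{(\alpha^2-4)^2},\qquad
\kappa_i(\alpha)=\alpha^2-a_ja_k\alpha+a_j^2+a_k^2-4.
\end{equation}
An element $\nu\in T$ acts by $(\eta,\eta')\mapsto(\nu\eta,\nu^{-1}\eta')$.
The move $m_k$ exchanges $\eta$ and $\eta'$, and $\rho_i$ acts as $t^2$.
If $\eta\eta'\neq0$, the conic is \emph{smooth} and $T$ acts simply transitively.
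Otherwise it is \emph{degenerate}.
It then consists of the \emph{node} $\eta=\eta'=0$ together with, in the split case only, two $T$-orbits exchanged by $m_k$.

Suppose instead that $\alpha=2\eps$, and put $\ell=v_j+\eps v_k$.
The equation becomes
\[
\ell^2-b_jv_j-b_kv_k+4-2\eps b_i+d=0,
\]
and the moves $m_j,m_k$ send $\ell$ to $b_j-\ell$ and $\eps b_k-\ell$. Note that
\begin{equation}\label{eqn:parabola}
b_j-\eps b_k=(2-\eps a_i)(a_j-\eps a_k).
\end{equation}
If this is non-zero, the conic is a \emph{parabola}.
Then $v_j$ and $v_k$ are quadratic polynomials in $\ell$, and $\rho_i$ permutes the $p$ points cyclically.
Otherwise the equation is a quadratic in $\ell$ with discriminant $(a_j^2-4)(2-\eps a_i)^2$, so the conic is empty, a pair of parallel lines, or a double line.
Parallel lines are exchanged by $m_k$, and $\rho_i$ is a non-zero translation on each.
Thus a parabolic conic other than a double line has $0$, $p$, or $2p$ points, on which $\langle m_j,m_k\rangle$ is transitive and $\rho_i$ has no fixed point.
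Double lines do not occur for generic $a$.

\subsection{Power sums}

Let $Y\subset X$ be $\Gamma$-invariant.
For $t\in\Fbar\setminus\{0,\pm1\}$ and $n\geq1$, put
\[
S_i(t,n)=\sum_{Y\cap C_i(t+t^{-1})}\eta^n=\sum_{Y\cap C_i(t+t^{-1})}\eta'^{\,n},
\]
and read this as $0$ if $t+t^{-1}\notin\F_p$.
The two sums agree because of $m_k$, so $S_i(t,n)=S_i(t^{-1},n)$.
Invariance under $\rho_i$ gives $S_i(t,n)=0$ unless $t^{2n}=1$.
In particular $S_i(t,1)=0$.

\begin{proposition}\label{prop:first}
Let $2\leq n\leq p-1$, and suppose $S_i(t,l)=0$ for all $i$, all $t$, and $0<l<n$.
Then there are $\delta_1,\delta_2,\delta_3\in\F_p$ such that, for all $i$,
\[
S_i(t,n)=\delta_j+(-t)^n\delta_k\qquad\text{whenever } t^{2n}=1\neq t^2.
\]
\end{proposition}

\begin{proof}
The derivation $D_i=F_k\,\partial/\partial v_j-F_j\,\partial/\partial v_k$ is tangent to the conics in direction $i$.
For a polynomial $G$, put $\Lambda_i(G)=\sum_Y D_iG$.
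Since $\sum_iF_iD_i=0$ and $\sum_iD_i(F_i)=0$, we have
\begin{equation}\label{eqn:relation}
\Lambda_1(F_1G)+\Lambda_2(F_2G)+\Lambda_3(F_3G)=0.
\end{equation}

We compute $\Lambda_i(G)$ one conic at a time, for $G$ of degree at most $n$ in $(v_j,v_k)$.
On a double line, $D_i=0$.
On a parabola, or on one of two parallel lines, $D_i$ is a constant times differentiation in a parameter ($\ell$ or $v_j$), in which $G$ has degree at most $2p-2$.
The derivative has no term of degree $p-1$ or $2p-2$, so its sum over $\F_p$ is zero.
Hence parabolic conics contribute nothing.

On any other conic, $G$ is a linear combination of $\eta^l$ and $\eta'^{\,l}$ with $0\leq l\leq n$, and
\[
D_i=-(t-t^{-1})\Big(\eta\frac{\partial}{\partial\eta}-\eta'\frac{\partial}{\partial\eta'}\Big).
\]
By hypothesis, then, $\Lambda_i(G)=0$ if $G$ has degree less than $n$ in $(v_j,v_k)$. In degree $n$ we find
\[
L_i(q):=\Lambda_i\big(v_j^{n-q}(-v_k)^q\big)=-n\sum_{t^{2n}=1\neq t^2}(t-t^{-1})\,t^q\,S_i(t,n).
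\]
The right side is an odd function of $q$ modulo $2n$, and $p\nmid2n$. Fourier inversion gives
\begin{equation}\label{eqn:inversion}
2n^2(t-t^{-1})S_i(t,n)=\sum_{q=1}^{n-1}L_i(q)(t^q-t^{-q}).
\end{equation}

Apply (\ref{eqn:relation}) to $G=v_j^{n-q-1}v_k^{q-1}$.
We have $\Lambda_i(F_iG)=(-1)^qL_i(q)$.
Moreover $F_jG$ has degree $q+1$ in $(v_k,v_i)$, and $F_kG$ has degree $n-q+1$ in $(v_i,v_j)$.
For $n\geq3$ this yields
\[
L_i(q)=0\quad(2\leq q\leq n-2),\qquad L_k(n-1)=(-1)^{n-1}L_i(1).
\]
Now (\ref{eqn:inversion}) reads
\[
2n^2S_i(t,n)=L_i(1)-t^nL_i(n-1)=L_i(1)+(-t)^nL_j(1),
\]
and we take $\delta_j=L_i(1)/(2n^2)$.
For $n=2$ we have $t^2=-1$ and $8S_i(t,2)=L_i(1)$.
These three numbers sum to zero by (\ref{eqn:relation}) with $G=1$, so the $S_i(t,2)$ can be written as $\delta_j-\delta_k$.
\end{proof}

\section{The Galois action}\label{sec:galois}

Put $N=p^2-1$ and $K=\Q(\mu_N)\subset\mathbb C$, and let $G_K$ be the absolute Galois group of $K$.
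A \emph{lift} is any group isomorphism $r\mapsto[r]$ from $\F_{p^2}^\times$ to $\mu_N\subset\mathbb C^\times$.
The group $\operatorname{Gal}(K/\Q)$ permutes the lifts simply transitively.
Each $\beta\in\F_p$ equals $r+r^{-1}$ for some $r$ with $r^p=r^{\pm1}$, and we put
\[
\tilde\beta=[r]+[r]^{-1}\in[-2,2].
\]
The map $\beta\mapsto\tilde\beta$ is injective and odd, and its values are algebraic integers.

If $\tilde\beta=2\cos\theta$ and $\tilde\beta'=2\cos\theta'$, let $J(\beta,\beta')$ be the closed interval with endpoints $2\cos(\theta\pm\theta')$.
Then $\tilde\alpha$ is an endpoint if and only if
\begin{equation}\label{eqn:reducible}
\alpha^2-\beta\beta'\alpha+\beta^2+\beta'^2-4=0.
\end{equation}
Indeed, for $\alpha=t+t^{-1}$, $\beta=r+r^{-1}$, and $\beta'=r'+r'^{-1}$, both conditions say that $t=r^{\pm1}r'^{\pm1}$ for some choice of signs.
We write $J_i=J(a_j,a_k)$, and note that $J(a_i,2)=\{\ta_i\}$.

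\subsection{Jacobi sums}

Let $U=\mathbb P^1_K\setminus\{0,1,\infty\}$.
The standard tangential base point at $0$ gives $\pi_1(U)=\Phi\rtimes G_K$ \cite[Section 15]{Deligne}.
Here $\Phi$ is the profinite group on loops $\gamma_0,\gamma_1,\gamma_\infty$ with the relation $\gamma_0\gamma_1\gamma_\infty=1$.
An element of $G_K$ raises $\gamma_0$ to a power given by the cyclotomic character, which is $1$ modulo $N$.
It does the same to $\gamma_1$ and $\gamma_\infty$ up to conjugacy.

Let $\psi:\Phi\to\F_{p^2}^\times$ be a character with $\psi(\gamma_0)\neq1$.
Each class in $H^1(\Phi,\psi)$, with coefficients in $\Fbar$, contains exactly one cocycle $f$ with $f(\gamma_0)=0$.
This space is a line, and $\sigma\in G_K$ acts on it by $(\sigma f)(g)=f(\sigma^{-1}g\sigma)$.
Given a lift, define
\[
w(\psi)=\frac{\arg[\psi(\gamma_0)]+\arg[\psi(\gamma_1)]+\arg[\psi(\gamma_\infty)]}{2\pi}-1\in\{0,1\},
\]
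with arguments in $(0,2\pi]$.
If $\psi(\gamma_1)$ or $\psi(\gamma_\infty)$ is $1$, then $w(\psi)=w(\psi^{-1})=1$.
Otherwise $w(\psi)+w(\psi^{-1})=1$.
Fix a generator $\xi$ of $\F_{p^2}^\times$.

\begin{lemma}\label{lem:jacobi}
For each lift, there is $\sigma\in G_K$ which acts on $H^1(\Phi,\psi)$ as $\xi^{w(\psi)+pw(\psi^p)}$ for all such $\psi$.
\end{lemma}

\begin{proof}
Choose a prime $\mathfrak p$ of $K$ above $p$, and identify its residue field with $\F_{p^2}$.
Then $\psi$ is the reduction of a character with values in $\mu_N$, which is the monodromy of a Kummer sheaf.
The first cohomology of that sheaf is free of rank one over $\mathcal O_{K,\mathfrak p}$ and reduces to $H^1(\Phi,\psi)$, by the same description in terms of cocycles.

Let $\varpi\equiv1\bmod N^2$ be a prime element of $\mathcal O_K$ not dividing $p$.
Modulo $\varpi$, the sheaf has trace function $(z/\varpi)^A((1-z)/\varpi)^B$, in terms of the $N$th power residue symbol.
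Put $C=-A-B$.
If $A,B,C$ are non-zero modulo $N$, the trace formula shows that a geometric Frobenius at $\varpi$ acts on the cohomology by the Jacobi sum
\[
-\sum_{z\neq0,1}\Big(\frac z\varpi\Big)^A\Big(\frac{1-z}\varpi\Big)^B.
\]
By Weil's theorem \cite{Weil}, for $\varpi\equiv1\bmod N^2$ this equals
\begin{equation}\label{eqn:weil}
\prod_{u\in(\Z/N)^\times}\tau_{-u}^{-1}(\varpi)^{\langle uA/N\rangle+\langle uB/N\rangle+\langle uC/N\rangle-1}.
\end{equation}
Here $\tau_u$ raises roots of unity to the power $u$, and $\langle\,\cdot\,\rangle$ is the fractional part, which we take in $(0,1]$.
If $B$ or $C$ is zero, the residue at the unramified puncture shows that Frobenius acts by the norm of $\varpi$. So (\ref{eqn:weil}) gives the action in this case too.

As $u$ varies, the exponent in (\ref{eqn:weil}) runs through the values of $w(\psi)$ for the different lifts.
The correspondence between $u$ and lifts does not depend on $\psi$, and replacing $u$ by $pu$ replaces $\psi$ by $\psi^p$.
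Let $u$ correspond to the given lift.
By Dirichlet's theorem for ray classes, we can choose $\varpi$ such that $\tau_{-u}^{-1}(\varpi)$ is $\xi$ modulo $\mathfrak p$ and $1$ modulo the other primes above $p$.
Modulo $\mathfrak p$, only the factors indexed by $u$ and $pu$ remain, and they give the stated value.
\end{proof}

We fix one such $\sigma$ for each lift.

\subsection{Pairs of pants}

The universal four-holed sphere is
\[
M=\{(z_1,z_2)\in U\times U:z_1z_2\neq1\}\longrightarrow U,\qquad \lambda=z_1z_2.
\]
The fibre over $\lambda$ is the $z_1$-line without $0,\lambda,1,\infty$.
Writing $\Pi$ for its geometric fundamental group, we have an exact sequence
\[
1\to\Pi\to\pi_1(M)\to\pi_1(U)\to1.
\]
We use the tangential base point given by Puiseux series in $z_1,z_2$, which lifts $G_K\subset\pi_1(U)$ to $\pi_1(M)$.
For small $\lambda>0$, the circle $|z_1|=|z_2|$ cuts the fibre into two pairs of pants, with coordinates $z_1$ and $z_2$.
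Thus $\Pi$ is the amalgam of two copies $\iota_1(\Phi)$ and $\iota_2(\Phi)$ of $\Phi$ along
\[
h=\iota_1(\gamma_0)=\iota_2(\gamma_0)^{-1}.
\]

We need the standard fact that \emph{$\iota_1$ and $\iota_2$ commute with $G_K$}; see \cite{IN} for degenerations in general.
Here it follows from Abhyankar's lemma.
The punctured formal neighbourhood of the divisor $z_2=0$ has coordinates $(z_1,\lambda)$ and fundamental group $(\Phi\times\widehat\Z(1))\rtimes G_K$, and $\iota_1$ is induced by its map to $M$.
In particular, the loop about $z_2=0$ centralises $\iota_1(\Phi)$ and lies over $\gamma_0$.
The same holds with the indices exchanged.

\begin{lemma}\label{lem:pants}
Fix a lift.
Let $\alpha=t+t^{-1}\in\F_p$ be non-parabolic, with $\operatorname{Im}[t]>0$.
Put $\nu=\xi^{1+p}$ if $\alpha$ is split and $\nu=\xi^{1-p}$ otherwise, so that $\nu$ generates $T$.
Let $\varrho:\Phi\to\SL_2(\Fbar)$ be a continuous representation with $\varrho(\gamma_0)=\diag(t,t^{-1})$ and traces $\beta,\beta'\in\F_p$ at $\gamma_1,\gamma_\infty$.
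If (\ref{eqn:reducible}) holds, assume that $\alpha$ is split.

Then $\varrho(\sigma^{-1}g\sigma)$ is obtained from $\varrho(g)$ by multiplying the upper right entry by $\nu^e$ and the lower left entry by $\nu^{e'}$.
The exponents depend only on $(\alpha;\beta,\beta')$ and the lift. With $J=J(\beta,\beta')$, they are
\[
(e,e')=\begin{cases}
(1,-1)&\text{if $\tilde\alpha$ lies below $J$,}\\
(0,0)&\text{if $\tilde\alpha$ lies in the interior of $J$,}\\
(-1,1)&\text{if $\tilde\alpha$ lies above $J$,}\\
(1,0)\text{ or }(0,1)&\text{if $\tilde\alpha$ is an endpoint and neither $\beta$ nor $\beta'$ is $\pm2$,}\\
(1,1)&\text{if $\tilde\alpha$ is an endpoint and $\beta$ or $\beta'$ is $\pm2$.}
\end{cases}
\]
\end{lemma}

\begin{proof}
Condition (\ref{eqn:reducible}) says that $\varrho$ is reducible.
In that case $\varrho$ is upper or lower triangular, with diagonal characters $\psi$ and $\psi^{-1}$.
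The diagonal entries of $\varrho(\gamma_1)$ are determined by two linear equations over $\F_p$, namely the traces at $\gamma_1$ and $\gamma_0\gamma_1$. Hence $\psi^p=\psi$.
The functions $\psi\varrho_{12}$ and $\psi^{-1}\varrho_{21}$ are cocycles for $\psi^2$ and $\psi^{-2}$ vanishing at $\gamma_0$.
Lemma~\ref{lem:jacobi} gives $(e,e')=(w(\psi^2),w(\psi^{-2}))$, as claimed.

Now let $\varrho$ be irreducible, with $\beta=r+r^{-1}$ and $\beta'=r'+r'^{-1}$.
We realise $\varrho$ by Euler's hypergeometric integral.
Using $N$th roots of $z_1$, $z_2$, $1-z_1$, $1-z_2$, and $1-\lambda$, define a Kummer character $\Psi$ of $\pi_1(M)$ whose values on loops about the zeros of these functions are respectively
\[
t,\qquad t^{-1},\qquad r/(tr'),\qquad trr',\qquad r^{-1}.
\]
The group $\pi_1(M)$ acts on $V=H^1(\Pi,\Psi)$ by $(gf)(y)=\Psi(g)f(g^{-1}yg)$, and the action factors through $\pi_1(U)$.
Normalising cocycles to vanish at $h$ gives
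\[
V=H^1(\Phi,\psi_2)\oplus H^1(\Phi,\psi_1),\qquad \psi_1=\Psi\circ\iota_1,\quad\psi_2=\Psi\circ\iota_2.
\]
The values of these characters at $(\gamma_0,\gamma_1,\gamma_\infty)$ are
\[
\psi_1:\ \Big(t^2,\frac r{tr'},\frac{r'}{tr}\Big),\qquad
\psi_2:\ \Big(t^{-2},trr',\frac t{rr'}\Big),
\]
and none of them is $1$.

Lifting $\gamma_0$ to the loops about $z_1=0$ and $z_2=0$ shows that it acts on the two summands by $t$ and $t^{-1}$.
These are the values of $\Psi$ about the two components of the stable fibre over $\lambda=0$.
Over $\lambda=1$, the components are $z_1z_2=1$ and the exceptional curve over $(1,1)$, with values $r^{-1}$ and $r$.
Over $\lambda=\infty$, they are $z_1=\infty$ and $z_2=\infty$, with values $r'$ and $r'^{-1}$.
The same argument therefore gives eigenvalues $r^{\pm1}$ for $\gamma_1$ and $r'^{\pm1}$ for $\gamma_\infty$.
This remains true when $r^2$ or $r'^2$ is $1$, because the topological monodromy is defined over $\Z[t^{\pm1},r^{\pm1},r'^{\pm1},(t^2-1)^{-1}]$ with $t,r,r'$ indeterminates.

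So $V$ has the same character as $\varrho$, and we may identify the two, with the summands as coordinate axes.
By Lemma~\ref{lem:jacobi}, $\sigma$ acts on $V$ by $\diag(B_2,B_1)$, where $B_l=\xi^{w(\psi_l)+pw(\psi_l^p)}$.
Hence upper right entries are multiplied by $B_1/B_2$, and lower left entries by its inverse.

Put $e=w(\psi_1)-w(\psi_2)$.
Let $\tau,\theta^-,\theta^+\in[0,\pi]$ be the absolute values of the principal arguments of $[t]$, $[r/r']$, $[rr']$.
From the definition, $w(\psi_1)=1$ exactly when $\tau>\theta^-$, and $w(\psi_2)=1$ exactly when $\tau<\theta^+$.
This gives the stated value of $e$.
The difference $w(\psi_1)-w(\psi_2)$ is unchanged on inverting $r$ or $r'$, and changes sign on inverting all of $t,r,r'$.
Therefore $w(\psi_1^p)-w(\psi_2^p)$ is $e$ if $t^p=t$, and $-e$ if $t^p=t^{-1}$.
In both cases $B_1/B_2=\nu^e$.
\end{proof}

\subsection{Action on the conics}

Representations in $\SL_2(\Fbar)$ of a finitely generated group have finite image, so points of $X$ are characters of $\Pi$.
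Conjugation by $\pi_1(M)$ sends each boundary loop to a conjugate of a power, with exponent $1$ modulo $N$.
This does not change a trace lying in $\F_p$.
Hence $\pi_1(U)$ acts on $X$, and its normal subgroup $\Phi$ acts as $\Gamma^+$.

\begin{proposition}\label{prop:action}
For each lift and each $i$, there is $\sigma_i\in\Phi\sigma$ preserving every conic $C_i(\alpha)$.
Suppose that $\alpha$ is not parabolic and that the conic is smooth or split.
Then $\sigma_i$ multiplies $\eta$ and $\eta'$, in some order, by $\nu^{e_1+e_2}$ and $\nu^{e_1'+e_2'}$.
Here $(e_1,e_1')$ and $(e_2,e_2')$ are the exponents of Lemma~\ref{lem:pants} for $(\alpha;a_j,a_k)$ and $(\alpha;a_i,2)$.
\end{proposition}

\begin{proof}
Permutations of the four punctures are defined over $\Q$ and permute the three cusps of $U$.
So the description above applies at the cusp where the loop $g_jg_k$ is pinched.
Transporting $\sigma$ from that cusp to the original base point gives an element $\sigma_i\in\Phi\sigma$.
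It raises $h=(g_jg_k)^{\pm1}$ to a power which is $1$ modulo $N$, and so preserves $v_i$.

Represent a point of $C_i(\alpha)$ by $\varrho$ with $\varrho(g_jg_k)=\diag(t,t^{-1})$, and put $A=\varrho(g_k)$ and $B=\varrho(g_i)$.
The diagonal entries of $A$ and $B$ are determined by $t$ and the boundary traces.
Up to additive constants,
\[
v_j=A_{12}B_{21}+A_{21}B_{12},\qquad v_k=-tA_{12}B_{21}-t^{-1}A_{21}B_{12},
\]
and $A_{12}A_{21}B_{12}B_{21}$ is constant.
Comparison with (\ref{eqn:eta}) gives $\eta=A_{12}B_{21}$ and $\eta'=A_{21}B_{12}$.

The loops $g_k$ and $g_i$ lie in different pairs of pants, with boundary traces $(\alpha,a_j,a_k)$ and $(\alpha,a_i,2)$.
Since $\gamma_0$ maps to $h$ in one and to $h^{-1}$ in the other, Lemma~\ref{lem:pants} applies to them with the basis in opposite orders.
So one of $\eta,\eta'$ is the product of the two upper right entries, and the other is the product of the two lower left entries.
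\end{proof}

Call a $\Gamma$-invariant set $Y\subset X$ \emph{stable} if it is preserved by $\sigma$ for every lift.
It is then preserved by each $\sigma_i$.
Double sign changes are twists by characters of $\Pi$ of order two, and they respect stability.
Since $\sigma_i$ normalises $\Gamma^+$, we have the following source of stable sets:
\begin{equation}\label{eqn:stable}
\text{if $H\subset X$ is preserved by $m_k$, and by $\sigma_i$ for every lift, then $\Gamma H=\Gamma^+H$ is stable.}
\end{equation}

We say that a real number \emph{separates} $\ta_i$ from $J_i$ if $\ta_i$ lies strictly on one side of it and $J_i$ lies strictly on the other.

\begin{corollary}\label{cor:separate}
Let $Y$ be stable, and suppose $S_i(t,n)\neq0$ with $0<n\leq p-2$. Put $\alpha=t+t^{-1}$.
Then the following hold for every lift.
\begin{enumerate}
\item If $n\neq(p\pm1)/2$, then $\tilde\alpha$ separates $\ta_i$ from $J_i$.
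\item If $a_j^2\neq4$ and $a_k^2\neq4$, then $\tilde\alpha\notin J_i$.
\end{enumerate}
\end{corollary}

\begin{proof}
The conic is not just a node, so Proposition~\ref{prop:action} applies.
Put $e=e_1+e_2$ and $e'=e_1'+e_2'$.
As $\sigma_i$ preserves $Y$, the order $|T|$ divides $ne$ and $ne'$.
Since $n<|T|$ and $|e|,|e'|\leq2$, both exponents are even, and both vanish unless $n=|T|/2$.

On a degenerate conic, $e+e'>0$.
On a smooth conic, $e_2=\pm1$ according to the side of $\ta_i$ on which $\tilde\alpha$ lies, so $e=0$ means separation.
This proves (1).
For (2), note that $e_2$ and $e_2'$ are always odd, while $\tilde\alpha\in J_i$ would make $e_1$ or $e_1'$ zero.
\end{proof}

\section{A single orbit: proof of Theorem~\ref{thm:generic}}\label{sec:generic}

\subsection{Vanishing power sums}

Let $Y$ be stable, and let $2\leq n\leq p-2$ satisfy the hypothesis of Proposition~\ref{prop:first}.
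Call a sign $\eps$ \emph{active} in direction $i$ if $\delta_j+\eps\delta_k\neq0$ and there exists $t\neq\pm1$ with $(-t)^n=\eps$.
The second condition only excludes $n=2$, $\eps=1$.
For an active sign, every such $t$ has $S_i(t,n)\neq0$, and in particular $t+t^{-1}\in\F_p$.
Thus, for every lift, Corollary~\ref{cor:separate} applies to all the numbers
\begin{equation}\label{eqn:mesh}
\tilde\alpha=2\cos(\pi l/n),\qquad 0<l<n,\quad(-1)^{n+l}=\eps.
\end{equation}
If one direction has an active sign, then at least two do.
For $n\geq3$, this is because each $\delta$ occurs in two directions. For $n=2$, it is because the three differences $\delta_j-\delta_k$ sum to zero.

Write $\ta_i=2\cos\theta_i$ with $0\leq\theta_i\leq\pi$, and put $\phi_i=\min(\theta_i,\pi-\theta_i)$.
By the \emph{arc} of $J_i$ we mean the interval $\arccos(J_i/2)\subset[0,\pi]$.
It is $[\,|\phi_j-\phi_k|,\phi_j+\phi_k]$ if $\ta_j\ta_k\geq0$, and the reflection of this interval in $\pi/2$ otherwise.

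\begin{lemma}\label{lem:half}
Suppose $n=(p\pm1)/2$, direction $i$ has an active sign, and $a_j,a_k\neq\pm2$.
Then $a_j$ and $a_k$ are non-split, and $a_i$ is split.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:separate}(2), the arc of $J_i$ avoids the points $\pi l/n$ of (\ref{eqn:mesh}).
Its length $2\min(\phi_j,\phi_k)$ is therefore less than $2\pi/n$.
The angle $\phi$ of a split parameter is a positive multiple of $2\pi/(p-1)$, and that of a non-split parameter is a positive multiple of $2\pi/(p+1)$.
Hence $n=(p-1)/2$, and for every lift the smaller of $\phi_j,\phi_k$ equals $\pi/(n+1)$ and belongs to a non-split parameter.
Also $n\geq3$, since an arc of length $2\pi/3$ contains $\pi/2$.

Suppose both parameters are non-split and $a_j\neq\pm a_k$.
The arc then has radius $\pi/(n+1)$ and centre $\pi q/(n+1)$, with $2\leq q\leq n-1$.
It contains both $\pi(q-1)/n$ and $\pi q/n$, which is impossible.

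So one parameter, say $a_j$, has $\phi_j=\pi/(n+1)$ for every lift.
Then there are only two primitive $(n+1)$th roots of unity, and
\[
(p,n,a_j^2)=(7,3,2)\quad\text{or}\quad(11,5,3).
\]
If $a_k$ were split, the arc would have centre $\pi q/n$ with $0<q<n$.
Some automorphism of $K$ fixes $\mu_{2n}$ and negates $\ta_j$, which is $\pm\sqrt2$ or $\pm\sqrt3$.
It moves the centre to $\pi(n-q)/n$.
As $n$ is odd, one of the two centres is forbidden.

Hence $a_k=\pm a_j$, and after a double sign change $a_k=a_j$.
The arc $[0,2\pi/(n+1)]$ contains $\pi/n$, so the active values of $t$ are those with $t^n=1$.
Take $t=2$ if $p=7$, and $t=5$ if $p=11$.
Then $\alpha=-1$ or $3$, and $\kappa_i(\alpha)=(\alpha-2)(\alpha+2-a_j^2)$ equals $3$ or $2$, a non-square in each case.
If $a_i\neq\alpha$, then (\ref{eqn:conic}) gives $\eta'^{\,n}=-\eta^n$, so $S_i(t,n)=0$, a contradiction.
Thus $a_i=\alpha$, which is split.
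\end{proof}

\begin{proposition}\label{prop:vanish}
If $a$ is generic and $Y$ is stable, then $S_i(t,n)=0$ for all $i$, all $t$, and $0<n\leq p-2$.
\end{proposition}

\begin{proof}
Take a counterexample with $n$ minimal.
Then $n\geq2$, and two directions have an active sign.
If $n=(p\pm1)/2$, Lemma~\ref{lem:half} makes one parameter both split and non-split.
So Corollary~\ref{cor:separate}(1) applies: for an active sign in direction $i$, all the numbers (\ref{eqn:mesh}) separate $\ta_i$ from $J_i$, for every lift.

We use two facts about algebraic integers.
First, the squared length of $J_i$ is $(4-\ta_j^2)(4-\ta_k^2)\neq0$, so for some lift $J_i$ has length at least $1$.
For that lift, $J_i$ lies in neither $(1,2]$ nor $[-2,-1)$. Consequently
\begin{equation}\label{eqn:norm}
\text{a number $\geq1$ and a number $\leq-1$ cannot both separate $\ta_i$ from $J_i$ for every lift.}
\end{equation}
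Second, the conjugates of a totally positive algebraic integer have mean at least $1$.
We apply this to sums of the numbers $c_i=\ta_i^2-2=2\cos2\phi_i$.
Let $N_i\geq2$ be the order of the root of unity with argument $2\theta_i$.
The conjugates of $c_i$ have mean $2\mu(N_i)/\varphi(N_i)$, in terms of the M\"obius and Euler functions.
This is $1$ for $N_i=6$, it is $1/2$ for $N_i=10$, and it is at most $1/3$ otherwise.
For odd $N_i$ it is at most $1/4$.

By (\ref{eqn:norm}), $n\leq5$, and if $n=4$ then only $l=2$ can occur in (\ref{eqn:mesh}).

\smallskip
\emph{The cases $n=2,4,5$.}
The numbers (\ref{eqn:mesh}) include either $0$ or two numbers of opposite signs.
So $0$ separates $\ta_i$ from $J_i$ in two directions, say $i=1,2$.
The endpoints of $J_i$ have product $c_j+c_k$ and sum $\ta_j\ta_k$. Hence for every lift
\[
c_1+c_3>0,\qquad c_2+c_3>0,\qquad\ta_1\ta_2\ta_3<0.
\]
Taking means, either $N_1=N_3=10$ or one of $N_1,N_3$ is $6$.
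In the latter case, one of $c_1,c_3$ equals $1$, and all conjugates of the other exceed $-1$.
The only orders $N_i\geq2$ for which no primitive root of unity has argument in $[2\pi/3,4\pi/3]$ are $4$, $6$, and $10$.
The same reasoning applies to $c_2+c_3$, so every $N_i$ is $4$, $6$, or $10$.
Thus each $\ta_i$ is, up to sign, one of
\[
\sqrt2,\qquad\sqrt3,\qquad2\sin(2\pi/5),\qquad2\sin(4\pi/5).
\]
An automorphism which cubes the eighth roots of unity and fixes $\mu_{15}$ negates all four numbers.
It therefore changes the sign of $\ta_1\ta_2\ta_3$, a contradiction.

\smallskip
\emph{The case $n=3$.}
Here (\ref{eqn:mesh}) is the single number $\eps$.
By (\ref{eqn:norm}), no direction has two active signs, so $\delta_1^2=\delta_2^2=\delta_3^2\neq0$.
The active sign in direction $i$ is then $\delta_j/\delta_k$, and these three signs have product $1$.
After a double sign change, we may assume that
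\begin{equation}\label{eqn:one}
\text{$1$ separates $\ta_i$ from $J_i$ for every $i$ and every lift.}
\end{equation}

We claim that $c_1+c_2+c_3>0$ for every lift.
The $\ta_i$ do not all exceed $1$, since then the endpoint $2\cos(\theta_2-\theta_3)$ of $J_1$ would too.
Say $\ta_1<1$.
Then $J_1\subset(1,2]$, so $\phi_2+\phi_3<\pi/3$.
We may assume $\phi_2\geq\phi_3$.
If $\phi_2\leq\pi/6$, then $c_2+c_3>2$ and the claim holds.
If $\phi_2>\pi/6$, then $\phi_1+\phi_2<2\pi/3$, because otherwise the arc of $J_3$ would contain $[\pi/3,2\pi/3]$.
Hence
\[
c_1+c_2+c_3>2\cos(4\pi/3-2\phi_2)+2\cos2\phi_2+2\cos(2\pi/3-2\phi_2)=0.
\]

Taking means, some $N_i$ is even.
Let $2^q\geq4$ be the largest power of $2$ dividing the order of one of the roots of unity with arguments $\theta_1,\theta_2,\theta_3$.
Take an automorphism of $K$ which negates the primitive $2^q$th roots of unity and fixes the roots of odd order.
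For every lift, it multiplies $(\ta_1,\ta_2,\ta_3)$ by a fixed triple of signs, not all positive.
We compare (\ref{eqn:one}) before and after applying it.
\begin{itemize}
\item Suppose there is one negative sign, at an index other than $i$. Then $1$ separates $\ta_i$ from both $J_i$ and $-J_i$. So $0<2-\ta_i<1$ for every lift, which is impossible for an algebraic integer.
\item Suppose there are two negative signs, one of them at $i$. Then $-1$ also separates $\ta_i$ from $J_i$, contrary to (\ref{eqn:norm}).
\item Suppose there are three. Then $1$ separates both $\ta_i$ and $-\ta_i$ from $J_i$. So $J_i\subset(1,2]$ for every lift, which we have excluded.\qedhere
\end{itemize}
\end{proof}

\subsection{Completing the proof}

Let $a$ be generic.
We first find a non-empty conic in $X^*$ on which $\langle m_j,m_k\rangle$ is transitive.
If $a\neq(0,0,0)$, then (\ref{eqn:parabola}) is non-zero for some $i$ and $\eps$, and we take that parabola.
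If $a=(0,0,0)$, take $t$ to be a generator of $T=\mu_{p+1}$, so that $\rho_i$ generates the subgroup $T^2$ of squares.
Here $\eta\eta'=\alpha^2/(\alpha^2-4)$ is a non-square, so
\[
(\eta'/\eta)^{(p+1)/2}=(\eta\eta')^{(p-1)/2}=-1.
\]
Thus $m_k$ exchanges the two $T^2$-orbits.
In either case, the $\Gamma$-orbit $Y$ containing the conic is stable by (\ref{eqn:stable}).

Apply Proposition~\ref{prop:vanish} to $Y$.
On a split conic, $\eta$ identifies the points where $\eta\neq0$ with $\F_p^\times$.
By Fourier inversion and the symmetry $m_k$, the set $Y$ contains either all or none of the points other than the node.
Accordingly $S_i(t,p-1)$ is $-1$ or $0$.
On a smooth non-split conic, the sums of $\eta^{\pm l}$ over $Y$ vanish for $0<l\leq(p+1)/2$, since $(p+1)/2\leq p-2$.
So again $Y$ contains all or none of the points, and $S_i(t,p-1)=0$.

Now use Proposition~\ref{prop:first} with $n=p-1$.
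If $t^{p-1}=-1$, then $t\notin\F_p$, so $0=S_i(t,p-1)=\delta_j-\delta_k$.
Hence $S_i(t,p-1)$ has the same value on all split conics in all three directions.
One of the invariant sets $Y$ and $X^*\setminus Y$ therefore meets split conics only in nodes.
Call it $Z$.

Fix a direction.
A parabolic conic meets $Z$ in $0$, $p$, or $2p$ points.
Any other conic meets $Z$ in $0$, $1$, or $p+1$ points.
So $|Z|$ is congruent modulo $p$ to the number of non-parabolic conics meeting $Z$, which is at most $p-2$.
By the divisibility theorem, that number is zero.
This holds in each direction, so $Z\subset\{\pm2\}^3$.
A parabolic conic meeting $Z$ would then have at most four points, whereas it has at least $p$.
Hence $Z$ is empty, and $Y=X^*$.\qed

\section{Special parameters: proof of Theorem~\ref{thm:special}}

After a permutation and a double sign change, we may take $a=(2,\beta,\beta)$, with $\beta=2$ if $\beta^2=4$.
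The equation is
\begin{equation}\label{eqn:special}
x_1^2+(x_2+x_3)^2+\beta x_1(x_2+x_3)=x_1x_2x_3.
\end{equation}
We use the quadratic obstruction of \cite[Section 3]{CLM} in the following form.
On $X^*$, put $\omega_1=\chi(x_1)$ if $x_1\neq0$, and $\omega_1=\chi(-1)$ if $x_1=0$.
The two roots $x_1$ of (\ref{eqn:special}) have product $(x_2+x_3)^2$, and if one is zero then the other is $-x_2^2\neq0$.
So $\omega_1$ is $\Gamma$-invariant.

\begin{lemma}\label{lem:halves}
Let $C$ be a non-parabolic conic in direction $i=2$ or $3$.
If $C$ is smooth, each level set of $\omega_1$ on $C$ is one $T^2$-orbit.
If $C$ is split and degenerate, each level set consists of two $T^2$-orbits exchanged by $m_k$.
In both cases the orbits of $\sigma_i$ on $C$ are the $T^2$-orbits, for every lift.
\end{lemma}

\begin{proof}
The discriminant of (\ref{eqn:special}) in the variable other than $x_1,x_i$ is
\begin{equation}\label{eqn:disc}
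x_1\big((\alpha^2-4)x_1-4x_i^2\big).
\end{equation}
Put $c=x_i^2/(\alpha^2-4)$.
The roots of (\ref{eqn:disc}) are $0$ and $4c$, so (\ref{eqn:eta}) gives $x_1=2c+\zeta+\zeta'$ and $\zeta\zeta'=c^2$, where $\zeta,\zeta'$ are constant multiples of $\eta,\eta'$.
Thus $x_1=(\zeta+c)^2/\zeta$ when $\zeta\neq0$.
In the split case this gives $\omega_1=\chi(\zeta)$.
In the smooth non-split case, $y=\zeta/c$ lies in $T$ and $x_1=c(2+y+y^{-1})$, with $c$ a non-square. So $\omega_1=-1$ exactly when $y\in T^2$.
Both descriptions remain valid at $x_1=0$.
This proves the statements about level sets.

In Proposition~\ref{prop:action}, both pairs of pants have traces $(\alpha;2,\beta)$.
So the exponents are $\pm2$, which proves the last statement.
\end{proof}

Put $n=(p-1)/2$.
In every direction $\ta_i\in J_i$, so nothing separates $\ta_i$ from $J_i$.
By Corollary~\ref{cor:separate}(1), Proposition~\ref{prop:first} applies with this $n$ to any stable $Y$.

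Suppose also that $Y\subset X^*$ and that $\omega_1$ is constant on $Y$.
By Lemma~\ref{lem:halves}, a non-parabolic conic in direction $2$ or $3$ meets $Y$ in a whole level set or not at all.
On a split conic, $\eta^n=\chi(\eta)$ is constant on the $n$ points of a level set with $\eta\neq0$.
Thus, for $i=2,3$ and $t\in\F_p\setminus\{0,\pm1\}$,
\begin{equation}\label{eqn:detect}
S_i(t,n)\neq0\quad\Longleftrightarrow\quad Y\text{ meets }C_i(t+t^{-1}).
\end{equation}

\subsection{Two orbits if $\beta^2\neq4$}

Let $W$ be a level set of $\omega_1$ in $X^*$.
Take $t$ to generate $\F_p^\times$ if $\beta$ is non-split, and $\mu_{p+1}$ if $\beta$ is split.
Then $C_2(t+t^{-1})$ is smooth, and $\rho_2$ is transitive on its intersection $H$ with $W$.
By Lemma~\ref{lem:halves} and (\ref{eqn:stable}), the orbit $Y=\Gamma H\subset W$ is stable.

Since $a_1=2$ is not split, Lemma~\ref{lem:half} shows that direction $1$ has no active sign.
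So $\delta_2=\delta_3=0$ if $n\geq3$, and $\delta_2=\delta_3$ if $n=2$.
In either case, the sums in (\ref{eqn:detect}) all agree up to sign.
Hence one of $Y$ and $W\setminus Y$, say $Z$, misses every split conic in directions $2$ and $3$.

In these directions, a non-split conic meets $Z$ in $0$ or $(p+1)/2$ points, since a degenerate one contains only the origin.
The parabolic conics are parabolas by (\ref{eqn:parabola}), and meet $Z$ in $0$ or $p$ points.
By the divisibility theorem, no non-split conic meets $Z$.
So $v_2,v_3\in\{\pm2\}$ on $Z$, which leaves no room for a parabola.
Thus $Z$ is empty and $W=Y$.

We count $W$ in direction $2$.
There are $(p-3)/2$ split values and $(p-1)/2$ non-split values.
If all these conics were smooth, they would contribute $(p-1)^2/2$ points to $W$.
The degenerate conic at $\alpha=\beta$ changes this by $(\chi(\beta^2-4)p-1)/2$.
By (\ref{eqn:disc}), $\omega_1=\chi(-1)$ on both parabolas.
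So the two orbits have sizes $p(p+\chi(\beta^2-4)\pm2)/2$, as stated.

\subsection{Four orbits if $\beta^2=4$}

The equation is now $(x_1+x_2+x_3)^2=x_1x_2x_3$.
By symmetry there are three invariants $\omega_1,\omega_2,\omega_3$, and their product is $1$.
Lemma~\ref{lem:halves} and (\ref{eqn:detect}) hold in every direction $i$, with $\omega_j$ in place of $\omega_1$.

The set where $\omega=(1,1,1)$ consists of the points whose coordinates are all squares.
Squaring the coordinates maps the non-zero solutions of $y_1^2+y_2^2+y_3^2=y_1y_2y_3$ onto this set.
The map is four-to-one and commutes with the moves.
By Theorem~\ref{thm:generic}, the set is a single orbit.

Let $W$ be one of the other three level sets of $\omega$.
On a split conic in direction $i$, we have $x_i=-(t-1)^2/t$, so $\omega_i=(-t)^n$.
Choose $i$ with $\omega_i=-1$ on $W$, and let $-t$ generate $\F_p^\times$.
This conic meets $W$ in a single $\rho_i$-orbit, which as before lies in a stable orbit $Y\subset W$.

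Now choose $i$ with $\omega_i=-\chi(-1)$ on $W$, so that $W$ misses the double line $x_i=0$.
The split conics in direction $i$ that meet $W$ all have the same value of $(-t)^n$, and hence of $S_i(t,n)$.
So one of $Y$ and $W\setminus Y$, say $Z$, misses all of them.
As before, the divisibility theorem shows that $Z$ misses the non-split conics too.
Thus $x_i=4$ throughout $Z$.
Invariance under $m_i$ forces $(x_j+x_k)^2=16$, and the equation then determines $x_jx_k$ from $x_j+x_k$.
Hence $|Z|\leq4<p$, so $Z$ is empty and $W=Y$.

Finally, $|X^*|=p^2$, and the Markoff surface has $p^2+3\chi(-1)p$ non-zero points \cite[Proposition 4.1]{CLM}.
The three sets $W$ have equal size by symmetry, so the sizes are as stated.\qed

\section{Composite moduli: proof of Theorem~\ref{thm:composite}}

We isolate one prime at a time using rotations of order $p$, an idea applied to the Markoff surface in \cite{BGS,MP}.
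For prime powers in the Markoff case, see \cite{Jang}.

Since $s$ is a unit modulo $Q$, we may use the coordinates $v$.
Write $Q=p^eQ'$, where $p$ is the largest prime factor and $p\nmid Q'$.
The map $\rho_i$ fixes $v_i$ and acts on $(v_j,v_k)$ by an affine map, whose linear part has determinant $1$ and trace $v_i^2-2$.
Its order modulo $Q'$ is prime to $p$, because $p\nmid q(q^2-1)$ for odd primes $q<p$.
Choose $R$ prime to $p$ such that each $\rho_i^R$ is trivial modulo $Q'$.
Let $\Delta$ be the normal subgroup of $\Gamma$ generated by these three powers.
It acts trivially modulo $Q'$, so by induction on $Q$ it suffices to show that $\Delta$ is transitive modulo $p^e$.

\subsection{Modulo $p$}

The parameters are generic and not all zero modulo $p$, so there is a parabola $C$, say in direction $i$.
It lies in one $\Delta$-orbit $B$, since $\rho_i^R$ is transitive on it.
The $\Delta$-orbits are permuted by $\Gamma$, so $m_j$ and $m_k$ preserve $B$.

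The coordinate $v_j$ takes $(p+1)/2$ values on $C$.
There are only $(p-3)/2$ split values, $(p-1)/2$ non-split values, and two parabolic values, so at least two types occur.
Points of the three types are fixed by $\rho_j^{(p-1)/2}$, $\rho_j^{(p+1)/2}$, and $\rho_j^p$ respectively.
These exponents are pairwise coprime, so $\rho_j$ preserves $B$.
Hence $\Gamma$ preserves $B$, and $B=X^*$ by Theorem~\ref{thm:generic}.

\subsection{From $p^f$ to $p^{f+1}$}

Fix $P_0\in C$ with $F_k(P_0)\neq0$, so that $v_i,v_j$ are local coordinates at $P_0$.
Let $P$ be a solution modulo $p^{f+1}$ reducing to $P_0$, and let $A$ be the linear part of $\rho_i$ at $P$.
For $g=\rho_i^{Rp^f}\in\Delta$, we have
\[
gP-P=(1+A+\dots+A^{Rp^f-1})(\rho_iP-P).
\]
The matrix $A$ is unipotent modulo $p$.
If $E^2\equiv0\bmod p$ and $p\geq5$, then
\[
\sum_{l=0}^{p-1}(1+E)^l\equiv p\Big(1+\frac{p-1}2E\Big)\pmod{p^2}.
\]
Applying this $f$ times shows that the geometric sum above is $p^f$ times an invertible matrix, whose reduction depends only on $P_0$.
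Since $\rho_iP_0\neq P_0$, we get $gP=P+p^fu$ for all such $P$.
Here $u$ is a non-zero tangent vector at $P_0$ with $u_i=0$, and hence $u_j\neq0$.

We need a second translation.
If $v_j(P_0)=\pm2$, the same argument for $\rho_j$ gives a non-zero vector with $j$th coordinate zero.
Otherwise, use the coordinates (\ref{eqn:eta}) in direction $j$, and put $\gamma=\rho_j^{|T|}$.
This element fixes $P_0$, and near $P_0$ it is the map
\[
(t,\eta,\eta')\mapsto(t,t^{2|T|}\eta,t^{-2|T|}\eta').
\]
We have $dt(u)\neq0$ and $p\nmid2|T|$, and $P_0$ is not a node because $F_k(P_0)\neq0$.
So $d\gamma(u)-u$ is a non-zero vector with $j$th coordinate zero.
The element $\gamma g\gamma^{-1}\in\Delta$ translates by $p^fd\gamma(u)$.

In both cases the translations span the tangent plane at $P_0$.
So $\Delta$ is transitive on the solutions modulo $p^{f+1}$ above any given solution modulo $p^f$ that reduces to $P_0$.
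Induction on $f$ completes the proof.\qed

\section{Examples outside the hypotheses}

For parameters that are neither generic nor special, divisibility by $p$ fails \cite{CLM}, and we do not classify the orbits.
Sections~\ref{sec:conics} and~\ref{sec:galois} still apply, but separation can now occur for every lift.

For $a=(2,\beta,-\beta)$ with $\beta\neq0$, the number $0$ separates $\ta_i$ from $J_i=\{-\ta_i\}$ for $i=2,3$.
Correspondingly, the points $v=(2,0,0)$ and $v=(2-\beta^2,0,0)$ form an orbit of size $2$.

For $a=(2,2,-2)$, every number in $(-2,2)$ separates $\ta_i$ from $J_i$, in every direction.
So $\sigma_i$ fixes each non-parabolic conic in direction $i$ pointwise.
This is consistent with the many small orbits listed in \cite[Table 1]{CLM}.

\end{document}
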